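\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title[Free energy approximation]{Free energy approximation for bipartite independent sets and related models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every fixed $\eps>0$, we estimate the number of independent sets in any bipartite graph on $n$ vertices within a factor $e^{\eps n}$ in randomized polynomial time. The algorithm applies to every log-supermodular partition function. For bipartite graphs of bounded degree, it shows that the free energy per vertex is determined by local statistics.
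\end{abstract}

\maketitle

\section{Introduction}

The hard-core model is the weighted count of the independent sets of a graph. For a graph $G$ with $n$ vertices and positive activities $\lambda=(\lambda_v)$, its \emph{partition function} is
\[
Z_G(\lambda)=\sum_{I}\ \prod_{v\in I}\lambda_v,
\]
where $I$ ranges over the sets of pairwise nonadjacent vertices. The \emph{free energy} is $\log Z_G(\lambda)$. On general graphs the free energy per vertex is hard to approximate. Sly and Sun showed that, above the uniqueness threshold, there is $c>0$ such that estimating $Z_G(\lambda)$ within $e^{cn}$ on regular graphs is impossible in randomized polynomial time unless $\mathrm{NP}=\mathrm{RP}$ \cite{SlySun}.

For bipartite graphs the counting problem is called \#BIS. It was singled out by Dyer, Goldberg, Greenhill, and Jerrum \cite{DGGJ}, and it is equivalent, under approximation-preserving reductions, to counting order ideals in posets and to the ferromagnetic Ising model with arbitrary fields \cite{DGGJ,GJ07}. Its approximation complexity is a central open problem in approximate counting. We settle the problem at the exponential scale: the free energy per vertex can be computed to any fixed accuracy, for all bipartite graphs and all activities.

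\begin{theorem}[Algorithmic]\label{Algorithmic}
There is a randomized algorithm which, given a bipartite graph $G$ with $n$ vertices, positive rational activities $\lambda$, and $0<\eps\le\frac12$, returns a number $W$ such that
\[
|W-\log Z_G(\lambda)|\le \eps n \quad \text{with probability at least $3/4$.}
\]
Its running time is $\exp\big(O(\eps^{-2}\log^3(1/\eps))\big)$ times a polynomial in the length of the input.
\end{theorem}

In particular, a factor $e^{o(n)}$ is attainable in polynomial time.\footnote{Take $\eps=(\log\log n)^{3/2}/(\log n)^{1/2}$.} A bipartite graph has at least $2^{n/2}$ independent sets, so Theorem \ref{Algorithmic} also approximates the logarithm of their number within any fixed relative error. We do not obtain a fully polynomial randomized approximation scheme (FPRAS) for \#BIS. That question remains open, and Section \ref{SectionLimit} explains how it is related to ours.

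Write $B_r(G,v)$ for the ball of radius $r$ around $v$, viewed as a rooted graph. When the degrees are bounded and all activities are equal, the free energy can be read off from these balls.

\begin{theorem}[Local]\label{Local}
For any $\Delta$, $\lambda>0$, and $\eps>0$, there are an integer $r$ and a function $F$ on isomorphism classes of rooted graphs such that
\[
\Big|\log Z_G(\lambda)-\sum_{v}F\big(B_r(G,v)\big)\Big|\le\eps n
\]
for every bipartite graph $G$ with $n$ vertices and maximum degree at most $\Delta$.
\end{theorem}

Thus, for fixed $\Delta,\lambda,\eps$, the estimate can be computed deterministically in linear time. Moreover, $\frac1n\log Z_G(\lambda)$ converges along every Benjamini--Schramm convergent sequence of bipartite graphs of bounded degree.\footnote{Such a sequence is one for which the distribution of $B_r(G,v)$, with $v$ a uniformly random vertex, converges for every $r$.} Convergence was proved in \cite{SlySun} when the local limit is a regular tree. Theorem \ref{Local} places no restriction on the limit or on $\lambda$.

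Accurate counting algorithms are known under additional hypotheses. These include correlation decay \cite{Weitz}, small degrees on one side of the bipartition \cite{LiuLu}, and expansion together with large activity \cite{JKP}. The problem stays \#BIS-hard in bounded degree above the uniqueness threshold \cite{Cai}. For the free energy, mean-field and correlation rounding methods give small errors when the interactions are dense \cite{Risteski,JKM,JKR}. The Bethe approximation is a lower bound \cite{Ruozzi} that can be computed for attractive models \cite{WellerJebara}, but it ignores short cycles. General bounds come from submodular optimization \cite{DjolongaKrause,ShpakovaBach} and, recently, from capacity estimates for totally unimodular polytopes \cite{LMY}. To our knowledge, no earlier polynomial-time method achieves a factor $e^{\eps n}$ for arbitrarily small $\eps$ on all bipartite graphs.

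The property of bipartite graphs that we use is supermodularity. A function $f:\{0,1\}^V\to\R\cup\{-\infty\}$ is \emph{supermodular} if
\[
f(x)+f(y)\le f(x\vee y)+f(x\wedge y)\quad\text{for all $x,y$.}
\]
We put $Z(f)=\sum_x e^{f(x)}$. As an input, $f$ is given by a consistent list of constraints of the forms $x_u\le x_v$, $x_u=0$, $x_u=1$, which describes where $f$ is finite, and by an oracle for its finite values, which are rational.

\begin{theorem}\label{MainTheorem}
For any supermodular $f$ in $n$ variables and any $0<\eps\le\frac12$, a randomized algorithm estimates $\log Z(f)$ within $\eps n$ with probability at least $3/4$. Its running time is $\exp\big(O(\eps^{-2}\log^3(1/\eps))\big)$ times a polynomial in $n$ and the bit length of the values of $f$.
\end{theorem}

The algorithm replaces the sum $Z(f)$ by a single maximization. The starting point is that, for a standard logistic random variable $\xi^*$,
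\begin{equation}\label{Logistic}
\log(e^{a_0}+e^{a_1})=\E\max(a_0,\,a_1+\xi^*).
\end{equation}
This is the basis of the perturbation methods of Papandreou and Yuille \cite{PY} and Hazan and Jaakkola \cite{HJ}. Applying \eqref{Logistic} to one variable at a time expresses $\log Z(f)$ exactly as $n$ alternating expectations and maxima. Perturbing all variables at once gives an upper bound \cite{HJ,ShpakovaBach}, and replicating variables gives lower bounds \cite{HMJ}.

We show that a number of alternations depending only on $\eps$ is enough, if each round treats a sparse random block of the remaining variables. Each expectation can then be replaced by an average of boundedly many samples, as in the sample average method of multistage stochastic optimization \cite{SwamyShmoys}. What results is the maximum of one supermodular function of $O_\eps(n)$ variables.

The difficulty is that the maximizer may steer the system to a state in which the next block is strongly correlated. We handle this by averaging the analysis over a small uniform field, which the maximizer never sees. Averaging over a field is a familiar way to control correlations in ferromagnets; see, for example, \cite{Chatterjee}. Here it gives a bound that holds for every assignment of the earlier variables.

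Section \ref{SectionMain} contains the construction and the proofs of the three theorems. Section \ref{SectionModels} treats other models and the dependence on $\eps$.

\section{Ferromagnetic free energies are ground state energies}\label{SectionMain}

Let $V$ be a set of $n\ge1$ elements, and write $|y|$ for the number of ones in a binary vector $y$. A function $f:\{0,1\}^V\to\R$ is \emph{$M$-Lipschitz} if changing one coordinate changes its value by at most $M$. We use three standard facts.

\begin{enumerate}\itemsep 4pt
\item[(A)] Let $P$ be proportional to $e^{g}$ for a finite supermodular function $g$. For $v\notin A$, the probability $P(y_v=1\mid y_A=z)$ is nondecreasing in $z\in\{0,1\}^A$. This follows from Holley's inequality \cite{Holley}.
\item[(B)] A supermodular function, presented as in the introduction, can be maximized in polynomial time \cite{Schrijver}.
\item[(C)] Let $g_1,\ldots,g_m$ be functions of the same $N$ independent random inputs. Suppose that changing one input changes each $g_i$ by at most $c$. Then
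\[
\E\max_i\,(g_i-\E g_i)\le c\sqrt{\tfrac12 N\log m}.
\]
This combines the bounded differences estimate for moment generating functions with the maximal inequality \cite[Sections 2.5 and 6.1]{BLM}.
\end{enumerate}

Fix $0<\eps\le\frac12$ and a positive integer $M\ge\log(1/\eps)$. Let $p$ be the largest power of $\frac12$ not exceeding $\eps^2/M$, and set
\[
T=\big\lceil p^{-1}\log(1/\eps)\big\rceil,\qquad K=\big\lceil (MT/\eps)^2\big\rceil .
\]

We need a bounded, finitely supported substitute for $\xi^*=\log\frac{U}{1-U}$, where $U$ is uniform on $(0,1)$. Truncate $\xi^*$ to $[-M,M]$. Replace $U$ by the midpoint of its cell in a partition of $(0,1)$ into $Q$ equal intervals, where $Q$ is the least power of two with $Q\ge 2M/\eps$. Finally, round the result to a rational number in $[-M,M]$ at distance at most $\eps$. These three steps cost at most $2e^{-M}$, $2M/Q$, and $\eps$ in the $L^1$ norm. By \eqref{Logistic}, the resulting random variable $\xi$ satisfies
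\begin{equation}\label{Discrete}
|\xi|\le M\quad\text{and}\quad \big|\E\max(a_0,a_1+\xi)-\log(e^{a_0}+e^{a_1})\big|\le4\eps\quad\text{for all $a_0,a_1\in\R$.}
\end{equation}

A \emph{round} on $R\subseteq V$ is a pair $(B,\xi)$ chosen as follows. The block $B$ contains each element of $R$ independently with probability $p$. The vector $\xi=(\xi_v)_{v\in B}$ consists of independent copies of the variable in \eqref{Discrete}.

\begin{definition}\label{TreeDefinition}
Consider the rooted tree of depth $T$ in which every internal node has $K$ children. Attach a set $R_a\subseteq V$ to each node $a$, starting with $V$ at the root. For each child $c$ of $a$, draw an independent round $(B_c,\xi_c)$ on $R_a$, and put $R_c=R_a\setminus B_c$.

Given $f:\{0,1\}^V\to\R$, define functions $W_a$ of $x\in\{0,1\}^{V\setminus R_a}$ recursively.
\begin{enumerate}\itemsep 4pt
\item If $a$ is a leaf, $W_a(x)$ is the maximum of $f(y)$ over all $y\in\{0,1\}^V$ extending $x$.
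\item Otherwise,
\[
W_a(x)=\frac1K\sum_{c}\ \max_{z\in\{0,1\}^{B_c}}\big(W_c(x,z)+\xi_c\cdot z\big),
\]
where the sum is over the children of $a$.
\end{enumerate}
The \emph{tree value} $W(f)$ is the value at the root, where $x$ is the empty assignment.
\end{definition}

The recursion unrolls to a single maximum. Introduce a vector of variables $z_c\in\{0,1\}^{B_c}$ for each node $c$ other than the root, and a vector $u_a\in\{0,1\}^{R_a}$ for each leaf $a$. The vectors $z_c$ along the path to $a$, together with $u_a$, form a point $y_a\in\{0,1\}^V$. Different subtrees involve different variables, so
\begin{equation}\label{Flat}
W(f)=\max_{z,u}\ \Big(K^{-T}\sum_{\text{leaves }a}f(y_a)+\sum_{c}K^{-\operatorname{depth}(c)}\,\xi_c\cdot z_c\Big).
\end{equation}
There are at most $K^Tn$ variables, and the objective is supermodular whenever $f$ is.

\begin{theorem}\label{TreeTheorem}
If $f:\{0,1\}^V\to\R$ is supermodular and $M$-Lipschitz, then
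\[
\E\,|W(f)-\log Z(f)|\le 29\,\eps n.
\]
\end{theorem}

For a real number $s$ and a partial assignment $x$, put
\[
L_s(x)=\log\sum_{y\text{ extends }x}e^{f(y)+s|y|},\qquad \overline L(x)=\frac1\eps\int_0^\eps L_s(x)\,ds.
\]
Let $R$ be the set of variables not assigned by $x$. We measure the excess gained in a round $(B,\xi)$ on $R$ by
\[
Y_s(x;B,\xi)=\max_{z\in\{0,1\}^B}\big(L_s(x,z)+\xi\cdot z\big)-L_s(x),\qquad
\overline Y(x;B,\xi)=\frac1\eps\int_0^\eps Y_s(x;B,\xi)\,ds.
\]
The next lemma is the only step in the proof of Theorem \ref{TreeTheorem} that uses supermodularity.

\begin{lemma}\label{OneRound}
Under the hypotheses of Theorem \ref{TreeTheorem}, every partial assignment $x$ satisfies
\[
\E\,\overline Y(x;B,\xi)\le 8\eps\,p\,|R|.
\]
\end{lemma}

\begin{proof}
Let $P_s$ be the probability measure on the extensions $y$ of $x$ that is proportional to $e^{f(y)+s|y|}$. Then
\[
L_s(x,z)-L_s(x)=\log P_s(y_B=z).
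\]
For $A\subseteq R$ and $v\in R\setminus A$, define the influence of $A$ on $v$ by
\[
I_s(v,A)=P_s(y_v=1\mid y_A\equiv1)-P_s(y_v=1\mid y_A\equiv0).
\]

We first bound the excess by the influences within the block. Fix $B$ and $s$, and for $v\in B$ set
\[
q_v(1)=P_s(y_v=1\mid y_{B\setminus v}\equiv1),\qquad q_v(0)=P_s(y_v=0\mid y_{B\setminus v}\equiv0).
\]
Expand $P_s(y_B=z)$ by the chain rule. The factor belonging to $v$ is an average of probabilities $P_s(y_v=z_v\mid y_{B\setminus v}=z')$, and by (A) each of these is at most $q_v(z_v)$. Hence $P_s(y_B=z)\le\prod_{v\in B}q_v(z_v)$ for every $z$, and
\[
Y_s(x;B,\xi)\le\sum_{v\in B}\max\big(\log q_v(0),\ \log q_v(1)+\xi_v\big).
\]
We have $q_v(0)+q_v(1)=1+I_s(v,B\setminus v)$. By \eqref{Discrete} and the inequality $\log(1+t)\le t$,
\begin{equation}\label{Within}
\E_\xi\,Y_s(x;B,\xi)\le\sum_{v\in B}I_s(v,B\setminus v)+4\eps|B|.
\end{equation}

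Next we bound the total influence of a fixed set $A\subseteq R$. Consider
\[
\varphi(s)=L_s(x,1_A)-L_s(x,0_A)-s|A|,
\]
where $1_A$ and $0_A$ are the constant assignments on $A$. Changing $y_A$ from $0_A$ to $1_A$ changes $f$ by at most $M|A|$, so $|\varphi(s)|\le M|A|$ for every $s$. Differentiation gives $\varphi'(s)=\sum_{v\in R\setminus A}I_s(v,A)$. Therefore
\begin{equation}\label{Total}
\frac1\eps\int_0^\eps\sum_{v\in R\setminus A}I_s(v,A)\,ds=\frac{\varphi(\eps)-\varphi(0)}{\eps}\le\frac{2M|A|}{\eps}.
\end{equation}

Finally we use the randomness of the block. For $v\notin A$, the probability that $B=A\cup\{v\}$ is $p/(1-p)$ times the probability that $B=A$. Thus
\[
\E\sum_{v\in B}I_s(v,B\setminus v)=\frac{p}{1-p}\ \E\sum_{v\in R\setminus B}I_s(v,B).
\]
Combining this identity with \eqref{Within} and \eqref{Total}, and using $\E|B|=p|R|$ and $p\le\eps^2/M\le\frac12$, we get
\[
\E\,\overline Y(x;B,\xi)\le\Big(\frac{4Mp}{\eps}+4\eps\Big)p|R|\le8\eps\,p|R|.\qedhere
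\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{TreeTheorem}]
We begin with the upper bound. For an internal node $a$, set
\[
D_a=\max\Big(0,\ \max_{x}\frac1K\sum_c\overline Y(x;B_c,\xi_c)\Big),
\]
where $x$ ranges over $\{0,1\}^{V\setminus R_a}$ and $c$ over the children of $a$. Define $U_a=0$ at the leaves and $U_a=D_a+\frac1K\sum_cU_c$ at the internal nodes. We claim that
\begin{equation}\label{Upper}
W_a(x)\le\overline L(x)+U_a\quad\text{for all $a$ and $x$.}
\end{equation}
At a leaf this holds because $f(y)\le L_s(x)$ whenever $y$ extends $x$ and $s\ge0$. For the inductive step, the maximum of an average is at most the average of the maxima, so
\[
\max_z\big(\overline L(x,z)+\xi_c\cdot z\big)\le\overline L(x)+\overline Y(x;B_c,\xi_c).
\]
Averaging over the children proves \eqref{Upper}.

To bound $D_a$, condition on $R_a$. The $K$ rounds at $a$ are determined by at most $Kn$ independent inputs. There is one for each child $c$ and each $v\in R_a$, recording whether $v\in B_c$ and, if so, the value of $\xi_{c,v}$. Adding an element $v$ to a block adds the term
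\[
\max_{b\in\{0,1\}}\big(\log P_s(y_v=b\mid y_B=z)+\xi_vb\big)\in[-M-\log2,\ M]
\]
to the function of $z$ that is maximized in $Y_s$. Changing one input therefore changes $\frac1K\sum_c\overline Y(x;B_c,\xi_c)$ by at most $3M/K$. Apply (C) to these functions and the zero function, at most $4^n$ functions in all. Together with Lemma \ref{OneRound}, this gives
\[
\E\,[D_a\mid R_a]\le8\eps\,p|R_a|+\frac{3Mn}{\sqrt K}.
\]
A node $a$ at depth $t$ has $\E|R_a|=(1-p)^tn$. Summing over the depths,
\[
\E\,U_{\mathrm{root}}\le8\eps n\sum_{t\ge0}p(1-p)^t+\frac{3MTn}{\sqrt K}\le11\eps n.
\]
Since $\overline L(\varnothing)\le\log Z(f)+\eps n$ and $U_{\mathrm{root}}\ge0$, we conclude from \eqref{Upper} that
\begin{equation}\label{PositivePart}
\E\,\big(W(f)-\log Z(f)\big)_+\le12\eps n.
\end{equation}

For the lower bound we follow the argument of \cite{HJ}. Given a block $B$, order its elements and choose each $z_v$ in turn so as to maximize $L_0+\xi_vz_v$, where $L_0$ is evaluated at the partial assignment made so far, including $z_v$. By \eqref{Discrete}, each choice loses at most $4\eps$ in expectation. Hence
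\begin{equation}\label{Greedy}
\E_\xi\max_z\big(L_0(x,z)+\xi\cdot z\big)\ge L_0(x)-4\eps|B|.
\end{equation}
We claim that, for a node $a$ at depth $t$ and any fixed $x$,
\[
\E\,[W_a(x)\mid R_a]\ge L_0(x)-\big((1-p)^{T-t}\log2+4\eps\big)|R_a|.
\]
At a leaf this holds because $x$ has $2^{|R_a|}$ extensions. For the inductive step, condition on the round $(B_c,\xi_c)$ at a child $c$. The conditional expectation of the maximum over $z$ is at least the maximum of the conditional expectations. Now apply the induction hypothesis and \eqref{Greedy}, and use
\[
|B_c|+|R_c|=|R_a|\quad\text{and}\quad\E\,[\,|R_c|\mid R_a]=(1-p)|R_a|.
\]
This proves the claim. At the root, $(1-p)^T\le\eps$ gives $\E\,W(f)\ge\log Z(f)-5\eps n$. The theorem follows from this inequality, \eqref{PositivePart}, and the identity $|w|=2w_+-w$.
\end{proof}

Hard constraints and large couplings can be removed at a small cost.

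\begin{lemma}\label{Smoothing}
Let $f:\{0,1\}^V\to\R\cup\{-\infty\}$ be supermodular and not identically $-\infty$. Then
\[
f_M(y)=\max_{x\in\{0,1\}^V}\big(f(x)-M\|x-y\|_1\big)
\]
is finite, supermodular, and $M$-Lipschitz, and $Z(f)\le Z(f_M)\le(1+e^{-M})^nZ(f)$.
\end{lemma}

\begin{proof}
Finiteness and the Lipschitz property are clear. The function $g(x,y)=f(x)-M\|x-y\|_1$ is supermodular in the pair $(x,y)$. If $x$ and $x'$ attain the maxima for $y$ and $y'$, then
\[
f_M(y)+f_M(y')\le g(x\vee x',y\vee y')+g(x\wedge x',y\wedge y')\le f_M(y\vee y')+f_M(y\wedge y').
\]
The bounds on $Z(f_M)$ follow by summing $e^{f(y)}\le e^{f_M(y)}\le\sum_xe^{g(x,y)}$ over $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Carry out the construction with $\eps_0=\eps/120$ in place of $\eps$ and with $M=\lceil\log(1/\eps_0)\rceil$, and return $W(f_M)$. By Theorem \ref{TreeTheorem} and Lemma \ref{Smoothing},
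\[
\E\,|W(f_M)-\log Z(f)|\le30\eps_0n=\eps n/4.
\]
Markov's inequality gives the asserted accuracy.

To compute $W(f_M)$, substitute the definition of $f_M$ in \eqref{Flat}, using a new vector $x_a$ for each leaf. The result is the maximum of a supermodular function of at most $2K^Tn$ variables, and (B) applies. Since $T=O(\eps^{-2}\log^2(1/\eps))$ and $\log K=O(\log(1/\eps))$, the running time is as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Algorithmic}]
Let $V_1\sqcup V_2$ be a bipartition of $G$. Encode a set $I$ by letting $x_v=1$ mean $v\in I$ for $v\in V_1$, and $v\notin I$ for $v\in V_2$. Then $I$ is independent exactly when $x_u\le x_v$ for every edge $uv$ with $u\in V_1$. On these points the logarithm of the weight of $I$ is an affine function of $x$, so it defines a supermodular function.

Rounding each $\log\lambda_v$ to a rational number within $\eps/2$ changes $\log Z_G(\lambda)$ by at most $\eps n/2$. Apply Theorem \ref{MainTheorem} with accuracy $\eps/2$.
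\end{proof}

For Theorem \ref{Local}, we consider functions of the form
\begin{equation}\label{Pairwise}
f(x)=\sum_vh_vx_v-\sum_{(u,v)}J_{uv}\,x_u(1-x_v),\qquad J_{uv}\ge0,
\end{equation}
where $(u,v)$ runs over the arcs of a directed graph on $V$. They are supermodular. We regard the directions and the numbers $h_v$ and $J_{uv}$ as marks on the graph, and distances ignore the directions.

For such $f$, the maximum \eqref{Flat} is a minimum cut problem. Local approximability of maximum flows in sparse networks is due to Cs\'oka \cite{Csoka}. We include a direct argument for the form we need.

\begin{proposition}\label{LocalPairwise}
For any $\Delta$, $C$, and $\eps>0$, there are an integer $r$ and a bounded measurable function $F$ on rooted marked graphs with the following property. If every vertex meets at most $\Delta$ arcs, and all $|h_v|$ and $J_{uv}$ are at most $C$, then the function \eqref{Pairwise} satisfies
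\[
\Big|\log Z(f)-\sum_vF(B_r(v))\Big|\le\eps n,
\]
where $B_r(v)$ is the marked ball around $v$.
\end{proposition}

\begin{proof}
We may assume $\eps\le\frac12$, and it suffices to obtain the error $30\eps n$. Choose a positive integer $M$ at least $\log(1/\eps)$ and at least $C(1+\Delta)$. Then $f$ is $M$-Lipschitz.

Generate the tree of Definition \ref{TreeDefinition} from independent labels $\omega_v$, one for each $v\in V$. For every node $c$ other than the root, $\omega_v$ contains a copy of $\xi$ and a coin that lands heads with probability $p$. The element $v$ joins $B_c$ if it is still available and that coin is heads. Each variable in \eqref{Flat} is a copy of some $v$. The set of copies of $v$ and their perturbations depend only on $\omega_v$.

Let $N\le K^Tn$ be the number of variables. Extend the objective of \eqref{Flat} to a concave function $\Phi$ on $[0,1]^N$ by replacing each product $y_u(1-y_v)$ with $(y_u-y_v)_+$. Rounding all coordinates at a common uniformly random threshold preserves $\Phi$ in expectation. Hence $\max\Phi=W(f)$.

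Choose supergradients of $\Phi$ by assigning to $t_+$ the derivative $1$ for $t>0$ and $0$ for $t\le0$. Each of their coordinates has absolute value at most $C(1+\Delta)+M\le2M$. Starting at the origin, run projected supergradient ascent on the cube with step size $1/(2M\sqrt\ell)$, and let $\bar y$ be the average of the first $\ell$ iterates. The cube has diameter $\sqrt N$ and the supergradients have norm at most $2M\sqrt N$. The standard estimate for this method \cite[Theorem 3.2]{Bubeck} gives
\[
0\le W(f)-\Phi(\bar y)\le\frac{2MN}{\sqrt\ell}.
\]
For $\ell=\lceil(2MK^T/\eps)^2\rceil$, the right side is at most $\eps n$. Neither $\ell$ nor the step size depends on $n$.

One step of the ascent updates the copies of $v$ using only the copies of $v$ and of its neighbors. Write $\Phi(\bar y)=\sum_v\Phi_v$, where $\Phi_v$ collects the linear terms in the copies of $v$ and the terms from the arcs leaving $v$. Then $\Phi_v$ depends only on the marks and labels within distance $r=\ell+1$ of $v$. Its expectation over the labels is a bounded measurable function $F(B_r(v))$ of the rooted marked ball. Theorem \ref{TreeTheorem} now gives the error bound $30\eps n$.
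\end{proof}

\begin{proof}[Proof of Theorem \ref{Local}]
Fix a bipartition $V_1\sqcup V_2$. For $J>0$, let $Z_J$ be the sum over all vertex sets $I$ of $\lambda^{|I|}e^{-Je(I)}$, where $e(I)$ counts the edges inside $I$. Deleting from $I$ the vertices of $V_1$ that have a neighbor in $I$ leaves an independent set, and $e(I)$ is at least the number of deleted vertices. Hence
\[
Z_G(\lambda)\le Z_J\le(1+\lambda e^{-J})^nZ_G(\lambda).
\]
Choose $J$ with $\lambda e^{-J}\le\eps/2$.

In the encoding used for Theorem \ref{Algorithmic}, we have $Z_J=\lambda^{|V_2|}Z(f)$, where $f$ has the form \eqref{Pairwise}. The arcs are the edges directed from $V_1$ to $V_2$, all couplings equal $J$, and $h_v$ is $\log\lambda$ on $V_1$ and $-\log\lambda$ on $V_2$. Proposition \ref{LocalPairwise}, with accuracy $\eps/2$, approximates $\log Z_G(\lambda)$ within $\eps n$ by a sum of terms, one for each $v$. The term for $v$ depends only on $B_r(G,v)$ and on the side containing $v$.

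The same estimate holds after exchanging $V_1$ and $V_2$. In the average of the two estimates, the term for $v$ depends only on $B_r(G,v)$.
\end{proof}

A single round containing all the variables would not suffice, even for the simplest instances.

\begin{example}
Split the variables into $n/2$ pairs. Let $f$ be $0$ when the two variables of every pair agree, and $-\infty$ otherwise. Then $\log Z(f)=\frac n2\log2$. With independent logistic perturbations on all variables,
\[
\E\max_x\big(f(x)+\xi^*\cdot x\big)=\frac n2\,\E\,(\xi_1^*+\xi_2^*)_+=\frac n2.
\]
In Definition \ref{TreeDefinition}, the two members of a pair fall in the same block with probability at most $p$.
\end{example}

\section{Further models with supermodular weights}\label{SectionModels}

\subsection{Ising models with arbitrary fields}

For couplings $J_{uv}\ge0$ and real fields $h_v$, the ferromagnetic Ising partition function is
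\[
Z_{\mathrm{Ising}}=\sum_{\sigma\in\{-1,1\}^V}\exp\Big(\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v\Big).
\]
There is an FPRAS when all fields have the same sign \cite{JS}. With fields of both signs the problem is equivalent to \#BIS \cite{GJ07}.

\begin{corollary}\label{Ising}
For arbitrary rational fields and nonnegative rational couplings, $\log Z_{\mathrm{Ising}}$ can be estimated within $\eps n$ in the time of Theorem \ref{Algorithmic}.

Suppose instead that the coupling is a fixed nonnegative constant, and that the fields are independent with a fixed bounded distribution. Then $\frac1n\E\log Z_{\mathrm{Ising}}$ converges along every Benjamini--Schramm convergent sequence of graphs of bounded degree.
\end{corollary}

\begin{proof}
Put $\sigma_v=2x_v-1$. Then $\sigma_u\sigma_v=1-2x_u(1-x_v)-2x_v(1-x_u)$, so the exponent is a constant plus a function of the form \eqref{Pairwise}. The first assertion follows from Theorem \ref{MainTheorem}.

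For the second, the constant is $\sum_{uv}J_{uv}-\sum_vh_v$, whose expectation per vertex converges. Apply Proposition \ref{LocalPairwise} to the remaining function. Averaging $F$ over the fields gives a function of the unmarked ball, and $\eps$ is arbitrary.
\end{proof}

For a constant field and graphs converging to trees, the limit was identified by Dembo and Montanari \cite{DM}.

\subsection{Potts models}

Fix an integer $q\ge2$. For a graph with $n$ vertices and positive rational edge weights $J_e$, let $c(\sigma)$ be the total weight of the edges whose endpoints receive different colors under $\sigma\in[q]^V$. The ferromagnetic Potts partition function is
\[
Z_{\mathrm{Potts}}=\sum_\sigma e^{-c(\sigma)}.
\]
For $q\ge3$, approximating it within a constant factor is \#BIS-hard \cite{GJ12}.

\begin{proposition}
For fixed $q$ and $\eps>0$, one can estimate $\log Z_{\mathrm{Potts}}$ within $\eps n$ in randomized polynomial time, with no restriction on the graph or the weights.
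\end{proposition}

\begin{proof}
Let $0<\theta<1$. By the sparsification theorem of Batson, Spielman, and Srivastava \cite{BSS}, we can find in polynomial time a weighted graph on the same vertices, with $m=O(n/\theta^2)$ edges, in which every cut is within a factor $1\pm\theta$ of the original cut. The quantity $c(\sigma)$ is half the sum of the cuts of the color classes, so it is preserved within the same factor.

The function $g(\beta)=\log\sum_\sigma e^{-\beta c(\sigma)}$ is convex, nonincreasing, and nonnegative, and $g(0)=n\log q$. Convexity gives
\[
g(1-\theta)\le g(1)+\theta n\log q\quad\text{and}\quad g(1+\theta)\ge g(1)-\theta n\log q.
\]
Thus sparsification changes $\log Z_{\mathrm{Potts}}$ by at most $\theta n\log q$. Choose $\theta$ so that this is at most $\eps n/2$.

For the sparse graph, use the random-cluster expansion
\[
Z_{\mathrm{Potts}}=\sum_{A}q^{\kappa(A)}\prod_{e\in A}(1-e^{-J_e})\prod_{e\notin A}e^{-J_e},
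\]
where $A$ is a set of edges and $\kappa(A)$ is the number of components of $(V,A)$. The function $\kappa$ is supermodular, and hence so is the logarithm of the summand. This remains true after rounding $\log q$ and the edge terms to nearby rational numbers. Since $m=O_{q,\eps}(n)$, Theorem \ref{MainTheorem} with a sufficiently small constant accuracy gives an error of at most $\eps n/2$, including the rounding.
\end{proof}

\subsection{Order ideals}

The order ideals of a poset are the binary vectors satisfying $x_u\le x_v$ whenever $v\le u$. Theorem \ref{MainTheorem}, applied to the function that is zero on these vectors, gives the following.

\begin{corollary}
For fixed $\eps>0$, the number of order ideals, or equivalently of antichains, in a poset with $n$ elements can be estimated within a factor $e^{\eps n}$ in randomized polynomial time.
\end{corollary}

\subsection{The dependence on the accuracy}\label{SectionLimit}

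The exponential dependence on $1/\eps$ in Theorem \ref{Algorithmic} comes from the depth of the tree. A polynomial dependence would give an FPRAS for \#BIS, by taking the accuracy proportional to $1/n$. The usual powering argument shows that a seemingly weaker improvement would do so as well.

\begin{proposition}
Suppose that, for some $c>0$, the logarithm of the number of independent sets in a bipartite graph with $n$ vertices can be estimated within $n^{1-c}$ in randomized polynomial time. Then \#BIS has an FPRAS.
\end{proposition}

\begin{proof}
Apply the algorithm to $k$ disjoint copies of the graph and divide the answer by $k$. The error is at most $n^{1-c}k^{-c}$, which is at most $\delta$ once $k\ge(n/\delta)^{1/c}$.
\end{proof}

Theorem \ref{Algorithmic} reaches the error $n/(\log n)^{1/2-o(1)}$ in polynomial time. We do not know how far it can be pushed toward this barrier.

\begin{question}
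Can $\log Z(f)$, for supermodular $f$, be estimated within $\eps n$ in time $\exp\big(\eps^{-o(1)}\big)$ times a polynomial? Can the algorithm of Theorem \ref{Algorithmic} be made deterministic without a bound on the degrees?
\end{question}

\end{document}
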